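\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cX{\mathcal X}
\def\fF{\mathfrak F}\def\fG{\mathfrak G}
\def\sd{\mathsf d}\def\sh{\mathsf h}\def\sT{\mathsf T}
\def\gr{\operatorname{gr}}\def\ch{\operatorname{ch}}\def\td{\operatorname{td}}
\def\GL{\operatorname{GL}}\def\PGL{\operatorname{PGL}}
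\def\Pic{\operatorname{Pic}}\def\Hom{\operatorname{Hom}}
\def\sm{\mathrm{sm}}\def\BM{\mathrm{BM}}

\begin{document}
\title{Positroid varieties, knots at infinity, and $P=W$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The knot at infinity of a plane curve $u\mapsto(u^k,\psi(u))$ is an iterated torus knot, with any number of cabling steps. We show that its braid variety is diffeomorphic to a relative compactified Jacobian, and that the Hodge filtration of the former is opposite to the perverse filtration of the latter. This gives the $P=W$ identity, as an isomorphism of bigraded rings, for ramified wild character varieties of arbitrary rank and with arbitrarily many levels. It also expresses one row of the Khovanov--Rozansky homology of these knots through Hilbert schemes of points. For torus knots we obtain the equality of the weight and perverse filtrations, proving the $P=W$ conjecture of Galashin and Lam for top-dimensional open positroid varieties.
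\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Galashin and Lam~\cite{GL21} attach a \emph{positroid Catalan number} to every $n$-cycle $f$. It is the Euler characteristic of the quotient $\cX^\circ_f$ of an open positroid variety by the diagonal torus. The mixed Hodge polynomial of $\cX_f^\circ$ refines this number and is one row of the Khovanov--Rozansky homology of a knot~\cite{GL24}.

For the top-dimensional variety $\cX^\circ_{k,n}$ with $\gcd(k,n)=1$, the knot is a torus knot and the polynomial is a rational $q,t$-Catalan number. Rational Catalan numbers also arise from the compactified Jacobian $J_{k,n-k}$ of the curve $y^k=x^{n-k}$. Following ideas of Shende, Treumann, and Zaslow~\cite{STZ}, Galashin and Lam~\cite[Section~1]{GL24} conjectured a geometric explanation: $\cX^\circ_{k,n}$ should retract onto $J_{k,n-k}$, with the weight filtration going to the perverse filtration. We deduce this conjecture from a comparison of filtrations that holds for a much larger class of knots. Cohomology has complex coefficients throughout.

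\subsection{Braid varieties and knots at infinity}
Fix $k\geq2$. For $1\leq i<k$, let $b_i(z)$ be the $k\times k$ identity matrix with the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ inserted in rows and columns $i,i+1$.

\begin{definition}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive braid whose closure is a knot. Set
\[
X(\beta):=\{z\in\C^\ell\mid\text{all leading principal minors of $b_{i_1}(z_1)\cdots b_{i_\ell}(z_\ell)$ equal $1$}\}.
\]
\end{definition}
This is the usual braid variety of the knot modulo its torus action. It is smooth and affine of dimension $2g=\ell-k+1$, where $g$ is the genus of the knot. We write $W_\bullet$ and $F^\bullet$ for the weight and Hodge filtrations on its cohomology.

Call $\psi\in\C[u]$ \emph{primitive} if the $k$ polynomials $\psi(\zeta u)$, $\zeta^k=1$, are distinct. As $x=u^k$ runs around a large circle, their values trace out a positive braid $\beta_\psi$ of length
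\begin{equation}\label{eq:length}
\ell=\sum_{\zeta^k=1,\ \zeta\neq1}\deg\bigl(\psi(u)-\psi(\zeta u)\bigr).
\end{equation}
Its closure $K_\psi$ is the knot at infinity of the curve $u\mapsto(u^k,\psi(u))$. It is an iterated torus knot. We assume $g\geq1$, since otherwise all spaces below are points.

\subsection{Curves with prescribed asymptotics}
Let $B$ be the set of polynomials $G(x,y)$, monic of degree $k$ in $y$, such that $G(u^k,y)$ has a root of the form
\begin{equation}\label{eq:root}
\eta(u)=\psi(u)+O(u^{-k-1})\in\C((u^{-1})).
\end{equation}
Adding one smooth point $\infty$ to the affine curve $G=0$ gives an integral projective curve $C_G$. These curves form a family $\cC\to B$ of arithmetic genus $g$, and $B\cong\C^g$; see Proposition~\ref{prop:family}. Let
\[
\pi:M_\psi\to B
\]
be the relative compactified Jacobian, parametrizing rank one torsion-free sheaves of degree zero on the curves $C_G$. The map $\pi$ induces the \emph{perverse filtration} $P_0\subset\dots\subset P_{2g}=H^*(M_\psi)$.

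Let $\cI$ be the universal sheaf on $\cC\times_BM_\psi$, trivialized along the section $\infty$, and let $\cA$ be its derived pushforward to $M_\psi$. The \emph{tautological classes} are
\[
a_j:=\ch_j(\cA)\in H^{2j}(M_\psi),\qquad j\geq1.
\]

\subsection{Main results}
\begin{theorem}\label{thm:main}
Let $\psi$ be primitive.
\begin{enumerate}
\item[(i)] Nonabelian Hodge theory gives a diffeomorphism $X(\beta_\psi)\cong M_\psi$. Let $H$ denote their common cohomology ring.
\item[(ii)] The perverse filtration is opposite to the Hodge filtration of $X(\beta_\psi)$, that is, $H=P_i\oplus F^{i+1}$ for all $i$. Consequently, there is a canonical isomorphism of bigraded rings
\[
\bigoplus_{i,j}\gr^P_iH^j(M_\psi)\ \cong\ \bigoplus_{i,j}\gr^W_{2i}H^j(X(\beta_\psi)).
\]
\item[(iii)] If $R\subset H$ is the subring generated by the tautological classes, then $P_i\cap R=W_{2i}\cap R$ for all $i$.
\end{enumerate}
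\end{theorem}

For general $\psi$ we do not prove that $P_i$ and $W_{2i}$ coincide as subspaces of all of $H$. For torus knots we do.

\begin{theorem}\label{thm:positroid}
Let $1\leq k<n$ with $\gcd(k,n)=1$. There is an embedding of $J_{k,n-k}$ into $\cX^\circ_{k,n}$ as a deformation retract. The induced isomorphism on cohomology takes $W_{2i}H^*(\cX^\circ_{k,n})$ to $P_iH^*(J_{k,n-k})$ for every $i$.
\end{theorem}

Up to a standard regrading, $\gr^WH^*(X(\beta))$ is the row of lowest $a$-degree in the reduced Khovanov--Rozansky homology of the closure of $\beta$; see~\cite{GL24,Tr}. (It is the top row in the conventions of~\cite{GL24}.) Part~(i) of the next result is therefore an analog at infinity, for this row, of the Oblomkov--Rasmussen--Shende conjecture~\cite{ORS}. Part~(ii) interprets the Catalan number of $K_\psi$ as a count of rational curves.

\begin{corollary}\label{cor:hilb}
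Let $\cC^{[m]}$ be the relative Hilbert scheme of $m$ points of $\cC\to B$.
\begin{enumerate}
\item[(i)] We have
\[
\sum_{m,j}\dim H^j(\cC^{[m]})\,q^mt^j=\frac{\sum_{i,j}\dim\gr^W_{2i}H^j(X(\beta_\psi))\,q^it^j}{(1-q)(1-qt^2)}.
\]
\item[(ii)] Only finitely many of the curves $C_G$ are rational, and $\chi(X(\beta_\psi))$ is the sum of the Euler characteristics of their compactified Jacobians.
\end{enumerate}
\end{corollary}

\begin{example}
For $k=2$ and $\psi=u^3$, the knot is the trefoil and $X(\beta_\psi)$ is the surface $z_1z_2z_3-z_1-z_3=1$. The space $M_\psi$ is the total space of the family of cubics $y^2=x^3+c$. The numerator in Corollary~\ref{cor:hilb} is $1+q^2t^2$, and the cuspidal cubic accounts for the Catalan number $2$. For $k=4$ and $\psi=u^6+u^5$, the knot is the $(2,11)$-cable of the trefoil. Here $\ell=17$, and both spaces have dimension $14$.
\end{example}

\subsection{Earlier work and further directions}
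The $P=W$ conjecture of~\cite{dCHM} was proved for tame character varieties in~\cite{MS,HMMS,MSY}; see~\cite{Su} for other groups. The proofs for $\GL_n$ rely on the generation of cohomology by tautological classes. In the wild setting, the results we know of treat the Painlev\'e spaces~\cite{Sz} and special cluster varieties~\cite{Zh}. For torus knots, the comparison of the cohomology of affine Springer fibers with that of wild moduli spaces is studied in~\cite{BBMY}.

When $K_\psi$ is not a torus knot, $M_\psi$ has no evident contracting $\C^*$-action, and we do not know whether $R=H$. We therefore work with a single class $\omega\in H^2$. As observed by Mellit~\cite{Me}, the curious Lefschetz property implies that $\omega$ determines $F^\bullet$. The relative hard Lefschetz theorem, by contrast, describes the action of $\omega$ only on $\gr^PH$. Our main step (Theorem~\ref{thm:grading}) lifts the perverse grading to $H$ compatibly with $\omega$. It uses the Fourier transform of Arinkin~\cite{Ar} and Maulik--Shen--Yin~\cite{MSY}. The use of Hecke operators is inspired by~\cite{HMMS}. We discuss related results and open problems in Section~\ref{sec:other}.

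\section{The weight filtration}\label{sec:betti}
\subsection{Chains of flags}
A \emph{closed chain} of type $\sigma_{j_1}\cdots\sigma_{j_r}$ is a cyclic sequence of $r$ complete flags in $\C^k$, whose $s$th step changes exactly the subspace of dimension $j_s$. The moduli space of closed chains is unchanged by braid moves and by cyclic rotation of the word. Let $\Delta$ be the half twist.

\begin{lemma}\label{lem:flags}
The variety $X=X(\beta)$ is the moduli space of closed chains of type $\beta\Delta^2$. Its tangent bundle is stably trivial, and $W_jH^j(X)=0$ for $j>0$.
\end{lemma}
\begin{proof}
The last copy of $\Delta$ joins two opposite flags. Move them to the standard pair, whose stabilizer is the torus $T\subset\PGL_k$. The remaining flags are parametrized by the open set $U\subset\C^\ell$ where the leading principal minors of $b_{i_1}(z_1)\cdots b_{i_\ell}(z_\ell)$ are nonzero.

An element $t\in T$ multiplies the diagonal factor in the Gauss decomposition of this matrix by $t\,w(t)^{-1}$, where $w$ is a $k$-cycle. The map $t\mapsto t\,w(t)^{-1}$ is an isomorphism from $T$ to the diagonal torus of $\operatorname{SL}_k$. Hence $U\cong X\times T$ and $U/T\cong X$. This proves the first two claims. Finally, $W_jH^j(U)$ is the image of $H^j(\PP^\ell)$, and this restriction map factors through $H^j(\C^\ell)$.
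\end{proof}

\subsection{The Lefschetz filtration}
Let $\omega$ be a nilpotent operator on a vector space $H$. We say that a grading $H=\bigoplus_{i=0}^{2g}H_i$ is \emph{adapted to $\omega$} if $\omega H_i\subset H_{i+2}$ and $\omega^r:H_{g-r}\to H_{g+r}$ is bijective for all $r\geq0$. Decomposing $H$ into strings, we find
\begin{equation}\label{eq:lef}
\bigoplus_{j\geq i}H_j=\sum_{a,b\geq0,\ a-b=i-g}\operatorname{im}\omega^a\cap\ker\omega^{b+1}.
\end{equation}
Thus all adapted gradings define the same decreasing filtration.

By~\cite{SW}, $X(\beta)$ is the cluster variety of the \emph{brick quiver} of $\beta$, with no frozen variables. The vertices in the $i$th column of this quiver are the intervals between consecutive occurrences of $\sigma_i$. Each column is a path, and intervals in adjacent columns are joined when they interlace. The exchange matrix $(e_{ij})$ is the intersection form of a Seifert surface, so it is unimodular for a knot. The following is the curious Lefschetz theorem for these cluster varieties.

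\begin{theorem}[{\cite{LS}, \cite[Section~10]{GLSBS}; see also~\cite{Me}}]\label{thm:curious}
The cohomology of $X=X(\beta)$ is of Hodge--Tate type, so that $H^*(X)=\bigoplus_iW_{2i}\cap F^i$. This grading is adapted to multiplication by a class $\omega\in F^2H^2(X)$.
\end{theorem}

\begin{lemma}\label{lem:H2}
For $X=X(\beta_\psi)$, the space $H^2(X)$ is spanned by $\omega$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flags} and Theorem~\ref{thm:curious}, $H^2(X)=F^2H^2(X)$ is the space of logarithmic $2$-forms. We bound its dimension as in~\cite{LS}. On a cluster torus, such a form equals $\sum c_{ij}\,d\log x_i\wedge d\log x_j$ for a constant skew-symmetric matrix $(c_{ij})$. After mutation at $i$, its residue $\sum_jc_{ij}\,d\log x_j$ must vanish on the divisor $\prod_jx_j^{e_{ij}}=-1$. Hence $c_{ij}=\lambda_ie_{ij}$ for some scalars $\lambda_i$. By skew-symmetry, $\lambda_i=\lambda_j$ whenever $e_{ij}\neq0$.

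It remains to see that the quiver is connected. Suppose it is not. Then either a generator lying between two nonempty columns occurs only once, or the occurrences of two adjacent generators with nonempty columns do not interlace cyclically. In both cases the diagram presents $K_\psi$ as a connected sum of two positive braid knots of positive genus. This is impossible, since torus knots and cable knots are prime~\cite{Sc}.
\end{proof}

\section{Compactified Jacobians}\label{sec:jac}
From now on we write $X=X(\beta_\psi)$ and $M=M_\psi$. The degree of a series in $\C((u^{-1}))$ is its largest exponent of $u$. Let $\delta(G)$ be the difference between the arithmetic and geometric genera of $C_G$.

\begin{proposition}\label{prop:family}\leavevmode
\begin{enumerate}
\item[(i)] The set $B$ is an affine space of dimension $g$. The curves $C_G$ form a flat projective family of integral, locally planar curves of arithmetic genus $g$.
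\item[(ii)] The variety $M$ is smooth of dimension $2g$.
\item[(iii)] The locus $\{G\in B\mid\delta(G)=j\}$ has dimension at most $g-j$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i): The polynomial $\prod_\zeta(y-\psi(\zeta u))$ lies in $B$. Fix any $G\in B$, with root $\eta$. Its other roots are the $\eta(\zeta u)$, and each difference $d_\zeta:=\eta(u)-\eta(\zeta u)$ with $\zeta\neq1$ has positive degree. For $Q\in\C[x,y]$ of degree less than $k$ in $y$, put
\[
r(u):=Q(u^k,\eta)/\partial_yG(u^k,\eta).
\]
If $G+Q$ has a root $\eta+\epsilon$ with $\deg\epsilon<-k$, then $r=-\epsilon\prod_{\zeta\neq1}(1-\epsilon(\zeta u)/d_\zeta)$, so $\deg r<-k$. Conversely, suppose $\deg r<-k$. By partial fractions, $\eta+\epsilon$ is a root of $G+Q$ provided that
\[
\epsilon=-r(u)\Bigl(1+\sum_{\zeta\neq1}\frac{r(\zeta u)}{d_\zeta+\epsilon}\Bigr)^{-1}.
\]
Iteration gives a solution of degree less than $-k$. By~\eqref{eq:length}, $\partial_yG(u^k,\eta)$ has degree $\ell$. Therefore
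\[
B=G+V,\qquad V:=\{Q\mid\deg Q(u^k,\eta)\leq\ell-k-1=2g-2\}.
\]

The roots of $G$ form one Galois orbit over $\C((x^{-1}))$, so $G$ is irreducible. The curve $C_G$ has one point at infinity, with local parameter $u^{-1}$. The coefficients of $\eta$ are polynomial functions on $B$. Gluing the disc with parameter $u^{-1}$ to the family of affine curves thus gives a finite flat cover $\cC\to\PP^1\times B$.

The form $dx/\partial_yG$ generates the dualizing sheaf $\omega_{C_G}$ on the affine curve, and it vanishes to order $\ell-k-1=2g-2$ at $\infty$. Hence $C_G$ has arithmetic genus $g$, and $Q\mapsto Q\,dx/\partial_yG$ identifies $V$ with $H^0(C_G,\omega_{C_G})$.

(ii), (iii): Let $\nu:\tilde C\to C_G$ be the normalization. The map $H^1(\tilde C,\omega_{\tilde C})\to H^1(C_G,\omega_{C_G})$ is an isomorphism, so $H^0(\omega_{C_G})$ surjects onto $\omega_{C_G}/\nu_*\omega_{\tilde C}$. In other words, the tangent space $V$ of $B$ surjects onto the quotient of $\cO_{C_G}$ by the conductor ideal. This transversality implies that $M$ is smooth~\cite[Sections~B, C]{FGvS}. It also implies~(iii), because the tangent cone to the equigeneric locus lies in the conductor ideal~\cite{DH}.
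\end{proof}

In particular, the general curve $C_G$ is smooth. Every fiber of $\pi$ is irreducible of dimension $g$, and line bundles are dense in it~\cite{AIK}. By the support theorem~\cite{Ngo,MY,MiS},
\begin{equation}\label{eq:support}
R\pi_*\C\cong\bigoplus_{i=0}^{2g}IC_i[-i].
\end{equation}
Here $IC_i$ is the intermediate extension of the local system $R^i\pi_*\C$ from the locus of smooth curves, where it is placed in degree zero. The perverse filtration satisfies $\gr_i^PH^j(M)=H^{j-i}(B,IC_i)$.

\section{Nonabelian Hodge theory}\label{sec:nah}
\subsection{The diffeomorphism}
Let $\phi(u)$ be the polynomial with $\phi(0)=0$ and $d\phi=\psi(u)\,d(u^k)$. The polynomials $\phi(\zeta u)$ are distinct. Let $\Sigma$ be the projective line with coordinate $u$, and consider two moduli spaces of rank $k$ objects on $\Sigma$ with a pole only at $\infty$.
\begin{itemize}
\item Stable parabolic Higgs bundles of parabolic degree zero, with polar part $\operatorname{diag}(d\phi(\zeta u))_\zeta$ and all weights congruent to $(k-1)/2$ modulo $\mathbb Z$.
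\item Irreducible connections with exponential factors $2\phi(\zeta u)$ and formal monodromy $(-1)^{k-1}$.
\end{itemize}
By the theorem of Biquard and Boalch~\cite{BB}, these are two complex structures on one hyperk\"ahler manifold $\tilde\cN$ of harmonic bundles. We descend this statement from the $u$-line to the $x$-line.

\begin{proposition}\label{prop:nah}
The complex manifolds $M$ and $X$ are two complex structures on one hyperk\"ahler manifold. In particular, $\td(M)=1$ in $H^*(M)$.
\end{proposition}
\begin{proof}
The group $\Gamma$ of $k$th roots of unity acts on $\Sigma$, and hence on $\tilde\cN$, preserving the hyperk\"ahler structure. A fixed point has a $\Gamma$-equivariant structure, unique up to a character. By uniqueness of the harmonic metric, it is the same for the Higgs bundle and for the connection.

Let $\cN$ consist of the fixed points for which $\Gamma$ acts by scalars on the fiber at $u=0$. We normalize this action to be trivial. Ratios of eigenvalues on that fiber are roots of unity, so $\cN$ is open and closed in the fixed locus. It is therefore a hyperk\"ahler manifold. Away from $\infty$, its points are pullbacks of Higgs bundles, or of connections, from the affine $x$-line.

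Conversely, take such a pullback with the prescribed data at $\infty$. We claim that it is stable. The object on the $x$-line has no proper nonzero subobject, because $\Gamma$ permutes the branches $\phi(\zeta u)$ transitively. So the pullback has no proper nonzero $\Gamma$-invariant saturated subobject. Applying this to the Harder--Narasimhan filtration and then to the socle, we see that the pullback is a direct sum of stable objects. The summands carry disjoint sets of branches, and $\Gamma$ permutes them transitively. Since $\Gamma$ acts trivially on the fiber at $0$, there is only one summand.

We now identify $\cN$ on the Higgs side. Write the Higgs field on the $x$-line as $\Theta\,dx$. The condition on its polar part says exactly that the eigenvalues of $\Theta$ satisfy~\eqref{eq:root}. Thus we are given $G\in B$ and a rank one torsion-free sheaf on the affine curve $G=0$. This sheaf has a unique extension of degree zero to $C_G$.

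The extension of the Higgs bundle over $\infty\in\Sigma$ is a $\Gamma$-invariant direct sum of lattices in the $k$ eigenlines. It is specified by one integer, and its degree is congruent to $k(k-1)/2$ modulo $k$. Exactly one choice gives parabolic degree zero. We obtain a holomorphic bijection, hence a biholomorphism, $M\to\cN$.

On the other side, $\cN$ consists of the connections on the affine $x$-line with exponential factors $2\phi(\zeta u)$. The condition on the formal monodromy is automatic. Indeed, on the $x$-line it is a monomial matrix for a $k$-cycle and has determinant $1$, so its $k$th power is $(-1)^{k-1}$. The irregular Riemann--Hilbert correspondence identifies these connections, biholomorphically, with closed chains of Stokes flags~\cite{Bo,STZ}. The type of the chain is the braid traced by the $\phi(\zeta u)$.

The polynomial $\phi/u^k$ is obtained from $\psi$ by rescaling its coefficients by positive numbers, so it traces out $\beta_\psi$. Multiplication by $x$ adds a full twist. The type of the chain is thus $\beta_\psi\Delta^2$, and $\cN\cong X$ by Lemma~\ref{lem:flags}.

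Finally, the two complex structures lie in a connected family, so $TM\cong TX$ as complex vector bundles. The bundle $TX$ is stably trivial by Lemma~\ref{lem:flags}.
\end{proof}

\subsection{Weights of tautological classes}
The next statement adapts an argument of Shende~\cite{Sh} to Stokes data. It is needed only for Theorems~\ref{thm:main}(iii) and~\ref{thm:positroid}.

\begin{proposition}\label{prop:weights}
We have $a_j\in W_{2j+2}\cap F^{j+1}$ in $H^*(X)$.
\end{proposition}
\begin{proof}
Let $\cE$ be the pushforward of $\cI$ to $\PP^1\times M$. Its restriction to $\infty\times M$ is filtered by trivial line bundles, so $a_j=\int_{\PP^1}\ch_{j+1}(\cE)$ for $j\geq1$. The universal Higgs bundle $\tilde\cE$ on $\Sigma\times\cN$ differs from the pullback of $\cE$ by modifications at $\infty$ with trivial quotients. Therefore
\[
k\,a_j=\int_\Sigma\ch_{j+1}(\tilde\cE).
\]

It suffices to compute this class over a large compact subset of $\cN$. There it depends only on the bundle over a large disc together with its frame on the boundary circle. In~\cite{BB}, the eigenframe of the Higgs field and the formal frame of the connection are asymptotic to the same model frame, up to diagonal factors independent of the point of $\cN$. We may thus use the connection.

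Trivialize the bundle over the disc by flat sections. On each Stokes sector there is a canonical fundamental solution, and consecutive solutions differ by unipotent Stokes matrices $S_1,\dots,S_s$. These are regular functions on $X$, and their product is a scalar~\cite{Bo}. Interpolate linearly between consecutive solutions. After removing the common exponential factor, the result is close to the formal frame. So, up to a fixed diagonal factor, the clutching function of $\tilde\cE$ is homotopic to the loop in $\PGL_k$ formed by the paths
\[
t\longmapsto S_1\cdots S_{i-1}\bigl(1+t(S_i-1)\bigr),\qquad 0\leq t\leq1,\quad i=1,\dots,s,
\]
or to its inverse.

These matrices are invertible for all $t\in\C$. The loop therefore extends to a morphism $c:O\times X\to\PGL_k$, where $O$ is a cycle of $s$ affine lines. Up to a constant, $a_j$ is the component in $H^1(O)\otimes H^{2j}(X)$ of the pullback under $c$ of a primitive class in $H^{2j+1}(\PGL_k)$. That class has Hodge type $(j+1,j+1)$ by~\cite[Section~9.1]{De}, and $H^1(O)$ has type $(0,0)$.
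\end{proof}

\section{Fourier transform and Hecke operators}\label{sec:fourier}
The goal of this section is the following result.

\begin{theorem}\label{thm:grading}
There is a grading $H^*(M)=\bigoplus_{i=0}^{2g}D_i$ adapted to $a_1$ such that $P_i=\bigoplus_{j\leq i}D_j$ for all $i$.
\end{theorem}

\subsection{The Poincar\'e sheaf}\label{sec:poincare}
We recall the results of Arinkin~\cite{Ar}; see~\cite{MSY} for the version in families. There is a symmetric maximal Cohen--Macaulay sheaf $\cP$ on $M\times_BM$, flat over each factor, which extends the normalized Poincar\'e line bundle. For $I\in M$, let $\cP_I$ be its restriction to the fiber of $\pi$ through $I$. The following properties hold.
\begin{enumerate}
\item[(P1)] The functor $\Phi$ with kernel $\cP$ is an autoequivalence of $D^b\mathrm{Coh}(M)$, and its inverse has kernel $\cP^\vee[g]$. The sheaf $\cP^\vee$ is also maximal Cohen--Macaulay and flat over each factor.
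\item[(P2)] For a line bundle $L$ of degree zero, $\cP_{L\otimes I}\cong\cP_L\otimes\cP_I$, also in families.
\item[(P3)] We have $(\alpha\times\mathrm{id})^*\cP\cong\cI$, where $\alpha:\cC\to M$ is the Abel map, given at smooth points by $p\mapsto\cO(p-\infty)$.
\end{enumerate}
Here we use that line bundles on $B$ are trivial. The relative dualizing sheaf of $\pi$ is pulled back from $B$, so it is trivial too. In~(P3), both sides are maximal Cohen--Macaulay, so it suffices to compare them away from the singular points of the curves, which have codimension at least two in $\cC$.

A kernel $\cK$ on $M\times_BM$ has a Riemann--Roch class $\tau(\cK)\in H_*^{\BM}(M\times_BM)$, which acts on $H^*(M)$ as a correspondence~\cite[Chapter~18]{Fu}. Since $\td(M)=1$, composition of kernels corresponds to composition of operators. Let
\[
\fF=\sum_j\fF_j\qquad\text{and}\qquad\fG=\fF^{-1}=\sum_j\fG_j
\]
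be the operators given by $\cP$ and $\cP^\vee[g]$, where $\fF_j$ and $\fG_j$ raise cohomological degree by $2(j-g)$.

\begin{theorem}[{\cite[Theorems~0.1 and~0.2]{MSY}}]\label{thm:MSY}\leavevmode
\begin{enumerate}
\item[(i)] (Fourier vanishing.) $\fG_i\fF_j=0$ whenever $i+j<2g$.
\item[(ii)] The perverse filtration is multiplicative.
\item[(iii)] The image of $\fF_j$ is contained in $P_j$.
\end{enumerate}
\end{theorem}

\subsection{The Hecke correspondence}
Put $Y:=M\times_B\cC\times_BM$. This is a Gorenstein variety of dimension $3g+1$, and we write its points as $(I_1,p,I_2)$. Let $Z$ be the projectivization of the universal sheaf. It parametrizes triples in $Y$ together with a subsheaf of $I_1(\infty)$ that has colength one at $p$ and is isomorphic to $I_2$. Let $\iota:Z\to Y$ be the natural proper map.

We will show that $\Phi$ turns the tensor product with $\cA$ into the correspondence $Z$. The argument follows the method by which Arinkin proves~(P1).

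Let $C^{\sm}$ denote the smooth locus of a curve $C=C_G$. Let $\Omega\subset Y$ be the set of triples satisfying
\[
I_1|_{C^{\sm}}\cong(I_2\otimes\alpha(p))|_{C^{\sm}}.
\]

\begin{lemma}\label{lem:dim}
Let $Y'\subset Y$ be a subvariety contained in $\Omega$. Then $\dim Y'\leq2g+1$. Suppose moreover that, at each point of $Y'$, the point $p$ is singular on its curve and at least one of $I_1,I_2$ is not invertible. Then $\dim Y'\leq2g-1$.
\end{lemma}
\begin{proof}
Fix a curve $C$ with $\delta=j$ and normalization $\tilde C$. Let $S$ be either its compactified Jacobian or the locus of non-invertible sheaves in it. Let $S'\subset S$ be a subvariety whose points have isomorphic restrictions to $C^{\sm}$.

Choose a subvariety $N\subset\Pic^0(C)$ of dimension $g-j$ that is quasi-finite over $\Pic^0(\tilde C)$. The kernel of $\Pic^0(\tilde C)\to\Pic(C^{\sm})$ is countable. Hence the action map $N\times S'\to S$ has countable, and therefore finite, fibers. It follows that $\dim S'\leq j$, and that $\dim S'\leq j-1$ in the non-invertible case.

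Now choose in turn the curve, the point $p$, one of the two sheaves, and the other sheaf. By Proposition~\ref{prop:family}(iii), the two bounds are
\[
(g-j)+1+g+j=2g+1\qquad\text{and}\qquad(g-j)+0+g+(j-1)=2g-1.\qedhere
\]
\end{proof}

Let $Y_s\subset Y$ be the closed subset where $p$ is a singular point of its curve. Over $Y\setminus Y_s$, the map $\iota$ is an isomorphism onto the graph $I_1\cong I_2(p-\infty)$.

\begin{lemma}\label{lem:Z}
The map $\iota$ is finite. The scheme $Z$ is a local complete intersection of pure dimension $2g+1$, and $\dim\iota^{-1}(Y_s)\leq2g-1$. On the open subset $Z^\circ=\{p\neq\infty\}$, we have $\tau(\cO_{Z^\circ})=[Z^\circ]$.
\end{lemma}
\begin{proof}
Every nonzero map $I_2\to I_1(\infty)$ is injective of colength one. Taking the support of the cokernel gives a morphism $\PP\Hom(I_2,I_1(\infty))\to C$. If the source has positive dimension, then some nonzero map vanishes at any prescribed smooth point. The morphism is then nonconstant, and a nonconstant morphism from a projective space is finite. Thus $\iota$ is finite.

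The image of $\iota$ lies in $\Omega$. If $p$ is singular, $I_1$ and $I_2$ cannot both be invertible. So Lemma~\ref{lem:dim} gives the bound on $\iota^{-1}(Y_s)$.

Near $p=\infty$ the scheme $Z$ is smooth. On $\C^2\times M$, the sheaf $\cI$ is the cokernel of $\Theta-y:\cE\to\cE$, where $\cE$ is its pushforward to the $x$-line and $\Theta$ is the Higgs field. Let $\PP(\cE)$ be the bundle of rank one quotients $\cE\to\cL$ over $\C_x\times M$. Then $Z^\circ$ is the zero scheme in $\PP(\cE)\times\C_y$ of a section of $\cE^\vee\otimes\cL$.

The ambient space is smooth of dimension $2g+k+1$, so each component of $Z^\circ$ has dimension at least $2g+1$. By the bound just proved, each component meets the graph, and hence has dimension exactly $2g+1$. The section is therefore regular. The virtual tangent bundle of $Z^\circ$ is
\[
TM+\cO^{\oplus2}+(\cE^\vee\otimes\cL-\cO)-\cE^\vee\otimes\cL=TM+\cO.
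\]
Its Todd class is $1$ by Proposition~\ref{prop:nah}.
\end{proof}

\begin{proposition}\label{prop:hecke}
The kernel of $\Phi\circ(\cA\otimes-)\circ\Phi^{-1}$ is the derived pushforward of $\cO_Z$ to $M\times_BM$.
\end{proposition}
\begin{proof}
Let $M_0$ be another copy of $M$, and let $\rho:Y\times_BM_0\to Y$ be the projection. On its source, form
\[
\cG:=\cP^\vee_{1,0}\otimes\cI\otimes\cP_{2,0},
\]
where the three factors are pulled back from the products of the three factors of $Y$ with $M_0$. Put $\cK:=R\rho_*\cG[g]$. By base change, the desired kernel is the pushforward of $\cK$ along $\cC$. It suffices to show that $\cK\cong\iota_*\cO_Z$.

\emph{Step 1: the support of $\cK$ lies in $\Omega$.} Let $J=\Pic^0(C)$, acting on the compactified Jacobian $\bar J$. By~(P2), each sheaf $\cP_I$ is equivariant for a commutative extension of $J$ by $\C^*$. The underlying $\C^*$-torsor of this extension is $\cP_I|_J$. By~(P3), the derived fiber of $\cK$ at $(I_1,p,I_2)$ is a shift of
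\[
R\Gamma\bigl(\bar J,\ \cP_{I_1}^\vee\otimes^L\cP_{\alpha(p)}\otimes^L\cP_{I_2}\bigr).
\]
The sum of the three extensions acts on its cohomology groups, which are finite-dimensional, and $\C^*$ acts with weight one. If one of the groups is nonzero, a common eigenvector gives a character that splits the extension. So the product of the three line bundles on $J$ is trivial. Pulling back along $\alpha:C^{\sm}\to J$, we get $(I_1,p,I_2)\in\Omega$.

\emph{Step 2: $\cK$ is a Cohen--Macaulay sheaf of pure dimension $2g+1$.} The three factors of $\cG$ are flat over the smooth variety $M_0$, with maximal Cohen--Macaulay fibers. Hence $\cG$ is a maximal Cohen--Macaulay sheaf. The map $\rho$ is flat, projective, and Gorenstein of relative dimension $g$. So $\cK$ lies in degrees at most $0$, and by duality $\cK^\vee:=R\mathcal Hom(\cK,\cO_Y)$ lies in degrees at most $g$.

By Step~1 and Lemma~\ref{lem:dim}, the support of $\cK$ has codimension at least $g$. It follows that $\cK^\vee$ lies in degrees at least $g$, so it is a sheaf placed in degree $g$. Dualizing again shows that $\cK$ lies in degrees at least $0$. This proves the claim.

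\emph{Step 3: comparison with $Z$.} Where $p$ is smooth, (P2) and~(P3) identify $\cI\otimes\cP_{2,0}$ with the family $\cP_{I_2(p-\infty)}$. By~(P1), $\cK$ is then the structure sheaf of the graph $I_1\cong I_2(p-\infty)$. Thus $\cK\cong\iota_*\cO_Z$ on $Y\setminus Y_s$.

Suppose that $p$ is singular and that $I_2$ is invertible. By~(P1) and~(P2), the fiber of $\cK$ vanishes unless $I_1\cong I_2\otimes\alpha(p)$, and this sheaf is not invertible. So Lemma~\ref{lem:dim} shows that the support of $\cK$ meets $Y_s$ in dimension at most $2g-1$.

By Lemma~\ref{lem:Z}, $\iota_*\cO_Z$ is also Cohen--Macaulay of pure dimension $2g+1$, with the same bound over $Y_s$. Each of the two sheaves is therefore the direct image of its restriction to $Y\setminus Y_s$, and they are isomorphic.
\end{proof}

Let $\sT$ be the operator on $H^*(M)$ given by the fundamental class $[Z]$. Since $\dim Z=2g+1$, it lowers cohomological degree by exactly $2$. Let $a$ denote multiplication by $a_1+a_2+\cdots$.

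\begin{corollary}\label{cor:hecke}
We have $\fF\,a\,\fG=\sT$.
\end{corollary}
\begin{proof}
Let $a_0$ be the rank of $\cA$. By Proposition~\ref{prop:hecke}, the operator $\fF(a_0+a)\fG$ is given by $\tau(\cO_Z)$. By Lemma~\ref{lem:Z}, the class $\tau(\cO_Z)-[Z]$ comes from the closed subset $\{p=\infty\}$. This subset maps isomorphically onto the diagonal of $M\times_BM$. Hence $\fF a\fG=\sT+\gamma$, where $\gamma$ is multiplication by some class in $H^*(M)$.

Apply both sides to $1$. The functor $\Phi$ sends the structure sheaf of the zero section of $\pi$ to $\cO_M$. So $\fG(1)$ is the class of the zero section. It is killed by $a$, because $B$ is contractible. Also $\sT(1)=0$ for degree reasons. Thus $\gamma=0$.
\end{proof}

\subsection{Lifting the perverse grading}
\begin{proof}[Proof of Theorem~\ref{thm:grading}]
Let $\sd$ act on $H^j(M)$ as multiplication by $j$, and set $\sd':=\fG\,\sd\,\fF$. Since $[\sd,\fF_j]=2(j-g)\fF_j$, we have
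\[
\sd'=\sd+\sum_{i,j}2(j-g)\,\fG_i\fF_j.
\]
The term $\fG_i\fF_j$ has cohomological degree $2(i+j-2g)$. By Theorem~\ref{thm:MSY}(i), the terms of negative degree vanish. Therefore
\[
\sd'=\sd-2\sh+(\text{terms of positive degree}),\qquad\text{where}\quad\sh:=\sum_j(g-j)\,\fG_{2g-j}\fF_j.
\]

We have $[\sd,\sT]=-2\sT$. By Corollary~\ref{cor:hecke}, this gives $[\sd',a]=-2a$. The component of degree $2$ of this identity reads $[\sd-2\sh,a_1]=-2a_1$. Since $[\sd,a_1]=2a_1$, we obtain
\begin{equation}\label{eq:key}
[\sh,a_1]=2a_1.
\end{equation}

The operator $\sh$ is a correspondence of degree zero over $B$, so it comes from an endomorphism of $R\pi_*\C$. In particular, it preserves $P_\bullet$. On the Jacobian of a smooth curve, $\fF_j$ is nonzero only on $H^{2g-j}$. Hence $\sh$ acts on $H^i$ of such a fiber by the scalar $i-g$. An endomorphism of $IC_i$ is determined by its restriction to a dense open set. By~\eqref{eq:support}, $\sh$ acts on $\gr^P_iH^*(M)$ by $i-g$.

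These scalars are distinct. So $\sh$ is diagonalizable, and its eigenspaces $D_i:=\ker(\sh-(i-g))$ split $P_\bullet$. By~\eqref{eq:key}, we have $a_1D_i\subset D_{i+2}$.

On a smooth fiber, $-a_1$ restricts to the theta class, so $a_1\neq0$. By Lemma~\ref{lem:H2} and Proposition~\ref{prop:nah}, $H^2(M)$ is one-dimensional. Thus $a_1$ is a nonzero multiple of a $\pi$-ample class. The relative hard Lefschetz theorem now shows that $a_1^r:D_{g-r}\to D_{g+r}$ is bijective.
\end{proof}

\section{Finishing the proofs}\label{sec:finish}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i): This is Proposition~\ref{prop:nah}.

(ii): By Lemma~\ref{lem:H2}, the classes $a_1$ and $\omega$ are nonzero multiples of each other. Theorems~\ref{thm:curious} and~\ref{thm:grading} therefore give two gradings adapted to the same operator. By~\eqref{eq:lef},
\[
F^i=\bigoplus_{j\geq i}D_j.
\]
Hence $H=P_i\oplus F^{i+1}$ and $D_i=P_i\cap F^i$.

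The filtrations $F^\bullet$ and $W_\bullet$ are multiplicative, and so is $P_\bullet$ by Theorem~\ref{thm:MSY}(ii). Thus both $P_i\cap F^i$ and $W_{2i}\cap F^i$ are ring gradings of $H$ that split $F^\bullet$. They give isomorphisms of bigraded rings $\gr^PH\cong\gr_FH\cong\gr^WH$.

(iii): By~(P3), $\cA=\Phi(\alpha_*\cO_{\cC})$. The image of $\alpha$ has codimension $g-1$, so $\ch(\alpha_*\cO_\cC)=\sum_{r\geq g-1}c_r$ with $c_r\in H^{2r}$. Consequently,
\[
a_j=\sum_{r\geq g-1}\fF_{j+g-r}(c_r)\in P_{j+1}
\]
by Theorem~\ref{thm:MSY}(iii). Together with Proposition~\ref{prop:weights}, this shows that $a_j$ is homogeneous of degree $j+1$ for both ring gradings. So the two gradings agree on $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positroid}]
Put $m=n-k$. If $k=1$ or $m=1$, both spaces are points. Otherwise take $\psi=u^m$.

Up to braid moves and rotation, $\beta_\psi\Delta^2$ equals $(\sigma_1\cdots\sigma_{k-1})^n$. A closed chain of this type is a cyclic sequence of $n$ lines in $\C^k$, any $k$ consecutive of which span $\C^k$. Modulo $\GL_k$, these sequences form the quotient by the torus of the locus in $\operatorname{Gr}(k,n)$ where all cyclically consecutive Pl\"ucker coordinates are nonzero. Thus $X\cong\cX^\circ_{k,n}$; compare~\cite{STWZ}.

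The action $(x,y)\mapsto(t^kx,t^my)$ of $\C^*$ induces actions on $\cC$, $B$, and $M$. The space $V$ of Proposition~\ref{prop:family} is spanned by monomials of weight at most $2g-2<km$. So the action contracts $B$ to $y^k-x^m$. The fiber of $\pi$ over this point is $J:=J_{k,m}$.

By the contraction, the preimage of an arbitrarily small weighted ball in $B$ is homotopy equivalent to $M$. Since $\pi$ is proper, such a preimage retracts onto $J$. Hence the inclusion $J\subset M$ is a homotopy equivalence. The pair can be triangulated, so $J$ is a deformation retract of $M\cong\cX^\circ_{k,n}$.

The perverse filtration on $H^*(J)$ is the one induced by the stalk of~\eqref{eq:support}, and it does not depend on the family~\cite{MY}. The isomorphism $H^*(M)\to H^*(J)$ is a direct sum of maps indexed by the summands of~\eqref{eq:support}. Each of these maps is then an isomorphism, so the two perverse filtrations correspond.

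Finally, Oblomkov and Yun~\cite{OY} proved that $H^*(J)$ is generated by tautological classes, namely the K\"unneth components of the Chern classes of the universal bundle $\cE$ on $\PP^1\times J$. We have $\ch(\cE)=k+[\mathrm{pt}]\cdot(\mathrm{const}+a_1+a_2+\cdots)$, so $R=H$. Theorem~\ref{thm:main}(iii) gives $P_i=W_{2i}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilb}]
(i): Since $M$ is smooth, the Macdonald formula of~\cite{MY,MiS} applies. It is the stated identity with $\gr^P_iH^j(M)$ in place of $\gr^W_{2i}H^j(X)$. Now use Theorem~\ref{thm:main}(ii).

(ii): Rational curves have $\delta=g$, so there are finitely many by Proposition~\ref{prop:family}(iii). The compactified Jacobian of any other curve has Euler characteristic zero~\cite{Be}. The claim follows from $\chi(X)=\chi(M)$.
\end{proof}

\section{Other interpretations and further directions}\label{sec:other}
\subsection{Beauville decompositions}
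On a family of smooth Jacobians, Theorem~\ref{thm:grading} is a form of the Beauville decomposition. Such decompositions need not extend over singular curves; see~\cite{BMSY} for obstructions and for the case of K3 surfaces. Our argument uses the special geometry of the family through the Todd class in Lemma~\ref{lem:Z} and the contractibility of $B$.

For the compactified Jacobian of a single curve, Maulik and Yun~\cite{MY} conjectured that the perverse filtration is opposite to the filtration~\eqref{eq:lef}. We understand that a proof has been announced by Y.~Yuan. Theorem~\ref{thm:grading} is the corresponding statement for the total space $M$.

\subsection{Beyond tautological classes}
The two ring gradings in the proof of Theorem~\ref{thm:main} differ by a canonical unipotent ring automorphism of $H$. It carries $P_i$ to $W_{2i}$ and fixes $R$ pointwise. In particular, the full equality $P=W$ would follow from either inclusion between the two filtrations.

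\begin{problem}
Is this automorphism the identity for every primitive $\psi$? For which $\psi$ is $R=H$?
\end{problem}

\subsection{Odd cohomology}
In~\cite{GL21}, Galashin and Lam ask for which knots the odd cohomology vanishes. Corollary~\ref{cor:hilb} shows that it vanishes for $K_\psi$ if and only if all the Hilbert schemes $\cC^{[m]}$ have no odd cohomology. We do not know when this happens. It would also be interesting to extend Theorem~\ref{thm:main} to links, and to the other rows of Khovanov--Rozansky homology by allowing a tame pole at $x=0$.

\end{document}
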